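\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\bt}{b_1^{(2)}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{On tame dynamical systems and free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tame dynamical systems need not admit an invariant probability measure. In the classical examples the obstruction is a nonabelian free subgroup of the acting group. We show that this alternative fails for tame systems in general. Every countable group with positive first $\ell^2$-Betti number has a minimal, strongly proximal, null (hence tame) action which is topologically free modulo a finite kernel. In particular, for every prime $p$ there is a finitely generated $p$-group $G$ for which the algebra $Tame(G)$ is not amenable, and for which the weak$^*$ version of Ryll-Nardzewski's theorem fails in the dual of a separable Banach space not containing $\ell_1$. In contrast, we prove this fixed point theorem for all groups satisfying a law, among them the nonamenable free Burnside groups. Finally we show that $Tame(H\wr\Z)$ is amenable for every group $H$.
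\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a discrete group. By a \emph{$G$-system} we mean a nonempty compact Hausdorff space $X$ on which $G$ acts by homeomorphisms. Given reals $\alpha<\beta$, a family $(f_i)_{i\in I}$ of real functions on $X$ is \emph{$(\alpha,\beta)$-independent} if
$$
\bigcap_{i\in I_0}\{f_i<\alpha\}\cap\bigcap_{i\in I_1}\{f_i>\beta\}\neq\emptyset
$$
for all disjoint finite sets $I_0,I_1\subset I$. The system $X$ is \emph{tame} if, for all $f\in C(X)$ and $\alpha<\beta$, every $(\alpha,\beta)$-independent subfamily of $\{f\circ g:g\in G\}$ is finite. It is \emph{null} if, for each $f,\alpha,\beta$, these subfamilies have bounded size. Nullness amounts to the vanishing of all topological sequence entropies; for this and for other descriptions of the two classes see \cite{KL,GM-rose}. The functions $g\mapsto f(gx)$, where $X$ is tame, $x\in X$ and $f\in C(X)$, form an algebra $Tame(G)$. We call it \emph{amenable} if it has a left invariant mean. A Banach space is \emph{Rosenthal} if it has no subspace isomorphic to $\ell_1$.

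Our starting point is the following pair of extensions of Ryll-Nardzewski's theorem, from \cite{NP} and \cite{GM-fp} respectively.

\begin{thm}\label{t:GM}
\emph{(Namioka--Phelps; Glasner--Megrelishvili)} Let $G$ be any group.
\begin{enumerate}
\item If $G$ acts by linear isometries on an Asplund space $V$, then every nonempty invariant weak$^*$ compact convex subset of $V^*$ contains a fixed point.
\item Every hereditarily nonsensitive $G$-system has an invariant probability measure.
\end{enumerate}
\end{thm}

Glasner and Megrelishvili conclude \cite{GM-fp} with a group of M\"obius transformations for which (1) fails for Rosenthal spaces and (2) fails for tame systems. This leaves the problem of deciding for which groups $Tame(G)$ is amenable. The problem is basic for the structure theory: by a theorem of Glasner \cite[Cor.~5.4]{Gl-str}, a minimal metrizable tame system with an invariant measure is \emph{almost automorphic}, that is, an almost one-to-one extension of an equicontinuous system.

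For the standard families of tame systems the answer is governed by free subgroups. The model result is the following \cite{Mar}.

\begin{thm}\label{t:Mar}
\emph{(Margulis)} A group of homeomorphisms of the circle preserves a probability measure or contains a nonabelian free subgroup.
\end{thm}

The same alternative holds for linear actions on real projective spaces, by Tits' theorem \cite{Tits}. It holds for actions on dendrites \cite{DM} and, more generally, on regular curves; see \cite[Theorem 7.6]{SWY} and the references there. All these actions are tame (for curves see \cite{GM-tree}). It is therefore natural to ask whether the alternative is a consequence of tameness alone. Equivalently: is $Tame(G)$ amenable whenever $G$ does not contain the free group $F_2$? This is the von Neumann--Day problem for the algebra $Tame(G)$.

In Section \ref{s:main} we show that the answer is negative, even for null systems. Our main result (Theorem \ref{t:main}) is that \emph{every countable group with positive first $\ell^2$-Betti number has an infinite, minimal, strongly proximal, null system, and acts on it topologically freely modulo a finite kernel}. Osin \cite{Osin} and L\"uck and Osin \cite{LO} constructed finitely generated torsion groups to which this applies. Thus a torsion group can act tamely with no invariant measure, and Theorem \ref{t:GM}.1 fails for torsion groups of isometries of separable Rosenthal spaces (Corollary \ref{c:torsion}).

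The main tool is the effective resistance metric of an electrical network. We prove that its horofunction compactification is a null system for \emph{every} network (Theorem \ref{t:null}). The proof combines the maximum principle with Maurey's empirical method \cite{Pis}. The absence of an invariant measure then comes from a known relation between resistances and $\ell^2$-cohomology, familiar from the formula for the expected degree in the free spanning forest \cite[Ch.~10]{LP}. That formula was applied to Dixmier's unitarizability problem by Epstein and Monod \cite{EM}, and this application led to Osin's examples. Functions and an identity closely related to those in Proposition \ref{p:nomeasure} were recently used by Osin, Toyosawa and Yang \cite[Lemma 4.5]{OTY} in their study of proper proximality. The new point here is that these functions generate a tame system.

In Section \ref{s:law} we show that the torsion groups above necessarily have unbounded exponent. Indeed, if $G$ satisfies a law then every tame $G$-system has an invariant measure (Theorem \ref{t:law}), and Theorem \ref{t:GM}.1 extends to Rosenthal spaces. Here the tool is a form of nonsensitivity along random walks.

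In Section \ref{s:wreath} we prove that $Tame(H\wr\Z)$ is always amenable. Hence the amenability of $Tame(G)$ neither implies nor follows from the absence of nonabelian free subgroups.

\section{Tame boundaries without free subgroups}\label{s:main}

\subsection{Tame systems and boundaries}

We write $P(X)$ for the compact convex $G$-system of Radon probability measures on $X$. The system $X$ is \emph{strongly proximal} if every orbit closure in $P(X)$ contains a point mass. A \emph{boundary} is a minimal strongly proximal system. For a boundary $X$, every orbit closure in $P(X)$ contains all the point masses. In particular, a boundary with more than one point has no invariant probability measure. An action is \emph{topologically free} if the fixed point set $\Fix(g)$ of every $g\neq e$ has empty interior.

The next lemma lists the known facts about these notions that we will use.

\begin{lem}\label{l:facts}
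\begin{enumerate}
\item Tameness and nullness pass to subsystems, to factors and to the actions of subgroups.
\item \cite{Ros} If $X$ is tame and $f\in C(X)$, then every sequence $(f\circ g_n)$ has a pointwise convergent subsequence. A metrizable system $X$ is tame iff every sequence in $G$ has a subsequence which converges pointwise on $X$.
\item \cite{GM-rose} If $G$ acts by linear isometries on a Rosenthal space $V$, then every nonempty invariant weak$^*$ compact subset of $V^*$ is a tame system. Every metrizable tame system is isomorphic to one of this form, with $V$ separable.
\item \cite[Section 3]{GM-fp} $Tame(G)$ is amenable iff every tame $G$-system has an invariant probability measure.
\item \cite[Ch.~III]{Gl-book} If $Q$ is minimal among the nonempty closed convex invariant subsets of $P(X)$, then the closure of the set of extreme points of $Q$ is a boundary.
\end{enumerate}
\end{lem}

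\subsection{The resistance compactification}

A \emph{network} is a countable set $\Gamma$ with a symmetric function $c:\Gamma\times\Gamma\to[0,\infty)$ such that $\sum_y c(x,y)<\infty$ for all $x$, and such that the graph with edges $\{(x,y):c(x,y)>0\}$ is connected. An \emph{automorphism} is a bijection of $\Gamma$ preserving $c$. We recall some standard notions; see \cite[Ch.~9]{LP}. For real functions on $\Gamma$ put
$$
\En(u,w)=\frac12\sum_{x,y}c(x,y)\,(u(x)-u(y))\,(w(x)-w(y)),\qquad \En(u)=\En(u,u),
$$
and let $D=\{u:\En(u)<\infty\}$. By connectedness, $\En$ makes the quotient $D/\R$ by the constants a Hilbert space, on which the functionals $u\mapsto u(a)-u(b)$ are bounded. If $\chi:\R\to\R$ is nondecreasing and $1$-Lipschitz and $u\in D$, then termwise comparison gives $\chi\circ u\in D$ and
\begin{equation}\label{e:trunc}
\En(\chi\circ u)\le\En(\chi\circ u,u).
\end{equation}

For $a,b\in\Gamma$ let $v_{a,b}\in D/\R$ be the vector satisfying
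$$
\En(v_{a,b},u)=u(a)-u(b)\qquad\forall u\in D.
$$
The number $R(a,b)=\En(v_{a,b})$ is the (free) \emph{effective resistance} between $a$ and $b$. Since $v_{a,b}=v_{a,o}-v_{b,o}$ for any $o\in\Gamma$, the function $\sqrt R$ is a metric. The symmetry of $\En$ gives the reciprocity law
\begin{equation}\label{e:recip}
v_{a,b}(x)-v_{a,b}(y)=v_{x,y}(a)-v_{x,y}(b).
\end{equation}
Expanding $\En(v_{x,o}-v_{b,o})-\En(v_{x,o}-v_{a,o})$, we see that $R(x,b)-R(x,a)$ differs from $2v_{a,b}(x)$ by a quantity independent of $x$. From now on $v_{a,b}$ denotes the representative
\begin{equation}\label{e:v}
v_{a,b}(x)=\tfrac12\bigl(R(x,b)-R(x,a)\bigr).
\end{equation}

\begin{lem}\label{l:max}
Let $a_i,b_i\in\Gamma$ for $1\le i\le m$, let $A=\{a_1,b_1,\dots,a_m,b_m\}$, and put
$$
\Phi=(v_{a_1,b_1},\dots,v_{a_m,b_m}):\Gamma\to\R^m .
$$
Then $\Phi(\Gamma)$ is contained in the convex hull of $\Phi(A)$. In particular,
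\begin{equation}\label{e:bound}
|v_{a,b}(x)|\le\tfrac12R(a,b)\qquad\forall a,b,x\in\Gamma.
\end{equation}
\end{lem}

\begin{proof}
By the separation theorem it is enough to show that every linear combination $u=\sum t_iv_{a_i,b_i}$ is bounded above by $M=\max_Au$. The function $w=\max(u-M,0)$ lies in $D$ and vanishes on $A$. Hence
$$
\En(w,u)=\sum t_i\,(w(a_i)-w(b_i))=0 .
$$
By \eqref{e:trunc}, $\En(w)=0$. So $w$ is constant, and therefore zero. For \eqref{e:bound} take $m=1$ and use \eqref{e:v}.
\end{proof}

\begin{defin}\label{d:Z}
The \emph{resistance compactification} $Z$ of $\Gamma$ is the closure of the image of the injective map
$$
\Gamma\to\prod_{a,b\in\Gamma}\bigl[-\tfrac12R(a,b),\tfrac12R(a,b)\bigr],\qquad x\mapsto(v_{a,b}(x))_{a,b}.
$$
\end{defin}

Thus $Z$ is a compact metrizable space. In view of \eqref{e:v} it is the horofunction compactification associated with $R$. We regard the set $\Gamma$ as a dense subset of $Z$, and we keep the notation $v_{a,b}$ for the coordinate functions on $Z$. An automorphism $g$ of $\Gamma$ preserves $R$. It therefore extends to a homeomorphism of $Z$, given by
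\begin{equation}\label{e:action}
v_{a,b}(gz)=v_{g^{-1}a,\,g^{-1}b}(z).
\end{equation}

\begin{thm}\label{t:null}
For every group $G$ of automorphisms of a network, the resistance compactification $Z$ is a null $G$-system.
\end{thm}

\begin{proof}
We begin with a covering estimate. Let $\Phi$ and $A$ be as in Lemma \ref{l:max}, let $r,\eps>0$, and suppose that $R(a_i,b_i)\le r$ for all $i$. Put
$$
k(m)=\lceil r^2\eps^{-2}\log(2m)\rceil .
$$
We claim that $\Phi(Z)$ is covered by at most $(2m)^{k(m)}$ closed balls of radius $\eps$ for the maximum norm on $\R^m$.

Let $z\in Z$. By Lemma \ref{l:max} and continuity, $\Phi(z)=\Ex\,\Phi(\xi)$ for some random element $\xi$ of $A$. Take $k=k(m)$ independent copies $\xi_1,\dots,\xi_k$ of $\xi$. Each coordinate of $\Phi$ takes values in an interval of length $r$, so Hoeffding's inequality gives
$$
\Prob\Bigl(\Bigl\|\Phi(z)-\frac1k\sum_{j=1}^k\Phi(\xi_j)\Bigr\|_\infty>\eps\Bigr)\le 2m\exp(-2k\eps^2/r^2)<1.
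$$
Hence $\Phi(z)$ is within $\eps$ of an average of $k$ points of $\Phi(A)$. There are at most $(2m)^k$ such averages, and the claim follows.

Now let $f\in C(Z)$ and $\alpha<\beta$. By uniform continuity there are $\eps>0$ and coordinates $v_{a_j,b_j}$, $1\le j\le l$, such that $|f(z)-f(z')|<\beta-\alpha$ whenever $z$ and $z'$ differ by at most $2\eps$ in each of these coordinates. Fix $r>\max_jR(a_j,b_j)$.

Suppose that $f\circ g_1,\dots,f\circ g_n$ is $(\alpha,\beta)$-independent. Let $\Phi$ be formed from the $m=ln$ functions $v_{a_j,b_j}\circ g_i$. By \eqref{e:action} and the invariance of $R$, the claim applies to $\Phi$. Independence provides one point of $Z$ for each subset of $\{1,\dots,n\}$, and the images of these points under $\Phi$ are pairwise more than $2\eps$ apart. Therefore
$$
n\log2\le k(ln)\log(2ln).
$$
The right side is $O(\log^2n)$, so $n$ is bounded in terms of $f,\alpha,\beta$.
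\end{proof}

\subsection{Groups with positive first $\ell^2$-Betti number}

In this subsection $G$ is a countable group whose first $\ell^2$-Betti number $\bt(G)$ is positive, possibly infinite. We use this assumption only through two of its consequences: $G$ is nonamenable \cite{CG}, and $H^1(G,\ell^2(G))\ne0$ \cite[Cor.~2.4]{PT}. So there is a cocycle $\sigma:G\to\ell^2(G)$ for the right regular representation which is not a coboundary. We may take it to be real valued. The function $u_0(x)=\sigma(x)(e)$ satisfies $u_0(xs)-u_0(x)=\sigma(s)(x)$, and consequently $u_0\notin\ell^2(G)+\R$.

Choose a symmetric probability measure $\mu$ on $G$ such that
\begin{equation}\label{e:mu}
\mu(s)>0\ \ \forall s\in G,\qquad\sum_s\sqrt{\mu(s)}<\infty,\qquad\sum_s\mu(s)\|\sigma(s)\|_2^2<\infty .
\end{equation}
Consider the network $\Gamma=G$ with $c(x,y)=\mu(x^{-1}y)$, on which $G$ acts by left translations. Let $Z$ be its resistance compactification. The last condition in \eqref{e:mu} says that $u_0\in D$.

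Let $Tu(x)=\sum_s\mu(s)u(xs)$ be the Markov operator. For bounded $u\in D$ we have
\begin{equation}\label{e:lap}
\En(u,1_x)=(I-T)u(x),
\end{equation}
where $1_x$ is the indicator function of $\{x\}$. For $u,w\in\ell^2(G)$ we have $\En(u,w)=\langle(I-T)u,w\rangle$. By Kesten's theorem \cite{Kes} the norm $\rho$ of $T$ on $\ell^2(G)$ is less than $1$. Hence $\En^{1/2}$ is an equivalent norm on $\ell^2(G)$, and $\ell^2(G)$ is a closed subspace of $D/\R$. This subspace is proper, since it misses $u_0$. Put
$$
\gamma_a=(I-T)^{-1}1_a\in\ell^2(G),\qquad h_s=v_{e,s}-(\gamma_e-\gamma_s).
$$

\begin{lem}\label{l:harm}
Each $h_s$ is a bounded element of $D$ with $Th_s=h_s$, and at least one $h_s$ is nonconstant. Moreover, $\sum_s\mu(s)R(e,s)>2$.
\end{lem}

\begin{proof}
Boundedness follows from \eqref{e:bound}. For $w\in\ell^2(G)$ we have $\En(\gamma_a,w)=w(a)$, so $h_s$ is $\En$-orthogonal to $\ell^2(G)$. By \eqref{e:lap}, $Th_s=h_s$. A function orthogonal to every $v_{e,s}$ is constant, so these vectors span a dense subspace of $D/\R$. They cannot all lie in the proper closed subspace $\ell^2(G)$. Thus some $h_s$ is nonconstant.

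By invariance and symmetry, $\gamma_s(s)=\gamma_e(e)$ and $\gamma_s(e)=\gamma_e(s)$. Orthogonality now gives
$$
R(e,s)=\En(\gamma_e-\gamma_s)+\En(h_s)=2\bigl(\gamma_e(e)-\gamma_e(s)\bigr)+\En(h_s).
$$
Since $(I-T)\gamma_e(e)=1$, we obtain
$$
\sum_s\mu(s)R(e,s)=2+\sum_s\mu(s)\En(h_s)>2. \qedhere
$$
\end{proof}

\begin{prop}\label{p:nomeasure}
The $G$-system $Z$ has no invariant probability measure.
\end{prop}

\begin{proof}
The continuous functions $\psi_s=\frac12R(e,s)-v_{e,s}$ are nonnegative on $Z$. For $x\in G$, reciprocity gives
$$
\psi_s(x)=v_{e,s}(e)-v_{e,s}(x)=v_{e,x}(e)-v_{e,x}(s).
$$
Hence, by \eqref{e:lap},
$$
\sum_s\mu(s)\psi_s(x)=\En(v_{e,x},1_e)=1-1_e(x)\le1 .
$$
So for every finite symmetric set $S\subset G$ the inequality $\sum_{s\in S}\mu(s)\psi_s\le1$ holds on all of $Z$.

Suppose that $\lambda\in P(Z)$ is invariant. By \eqref{e:action},
$$
\lambda(v_{e,s^{-1}})=\lambda(v_{s,e})=-\lambda(v_{e,s}).
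$$
As $\mu$ and $S$ are symmetric, integration of the inequality gives $\sum_{s\in S}\mu(s)R(e,s)\le2$. For large $S$ this contradicts Lemma \ref{l:harm}.
\end{proof}

Theorem \ref{t:null} and Proposition \ref{p:nomeasure} already show that $Tame(G)$ is not amenable. To describe the dynamics on $Z$ we need a contraction property of the convolution powers $\mu^n$.

\begin{lem}\label{l:sync}
For all $a,b\in G$,
$$
\lim_{n\to\infty}\ \sup_{z,z'\in Z}\ \sum_g\mu^n(g)\,|v_{a,b}(gz)-v_{a,b}(gz')|^2=0 .
$$
\end{lem}

\begin{proof}
Since $v_{a,b}=v_{e,b}-v_{e,a}$, we may assume that $(a,b)=(e,s)$. The sum is continuous in $(z,z')$, so it suffices to estimate it at points $x,x'\in G$. Put $u=v_{x,x'}-v_{x,x'}(e)$. By \eqref{e:recip} and \eqref{e:bound},
$$
|u(y)-u(y')|\le R(y,y')\qquad\forall y,y'\in G.
$$
Substituting $y=g^{-1}$ and using \eqref{e:action}, \eqref{e:recip} and the symmetry of $\mu^n$, we see that the sum in question equals
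$$
J_n=\sum_y\mu^n(y)\,|u(y)-u(ys)|^2 .
$$

Let $M=n^4+R(e,s)$ and let $w$ be the truncation of $u$ to $[-M,M]$. By \eqref{e:trunc},
$$
\En(w)\le\En(w,u)=w(x)-w(x')\le2M .
$$
If $R(e,y)\le n^4$, then $u$ and $w$ agree at $y$ and at $ys$. Also $\mu^n(y)=\langle T^n1_y,1_e\rangle\le\rho^n$. So these points $y$ contribute to $J_n$ at most $2\rho^n\En(w)/\mu(s)$.

For the remaining points, note that $R(e,t)=\En(v_{e,t})\ge\mu(t)R(e,t)^2$, so that $R(e,t)\le1/\mu(t)$. By \eqref{e:mu} the number $C=\sum_t\mu(t)\sqrt{R(e,t)}$ is finite. As $\sqrt R$ is a left invariant metric, $\sum_y\mu^n(y)\sqrt{R(e,y)}\le Cn$. Hence $\mu^n\{y:R(e,y)>n^4\}\le C/n$. Altogether,
$$
J_n\le\frac{4\rho^n\,(n^4+R(e,s))}{\mu(s)}+\frac{C\,R(e,s)^2}{n}.
$$
This bound does not depend on $x,x'$ and tends to $0$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{t:main}
Let $G$ be a countable group with $\bt(G)>0$. Then there is an infinite metrizable $G$-system $X$ such that:
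\begin{enumerate}
\item $X$ is null, and in particular tame.
\item $X$ is minimal and strongly proximal.
\item The kernel $N$ of the action is finite, and the action of $G/N$ is topologically free.
\end{enumerate}
Consequently $Tame(G)$ is not amenable.
\end{thm}

\begin{proof}
Enumerate the coordinates of $Z$ as $v_1,v_2,\dots$ and use the metric
$d(z,z')=\sum_j2^{-j}\min(1,|v_j(z)-v_j(z')|)$. By Lemma \ref{l:sync}, $\sum_g\mu^n(g)\,d(gz,gz')\to0$ uniformly in $z,z'$. So for every $\lambda\in P(Z)$ there are $g_n\in G$ with
$$
\iint d(g_nz,g_nz')\,d\lambda(z)\,d\lambda(z')\to0,
$$
and then every limit point of $(g_n\lambda)$ is a point mass. Thus $Z$ is strongly proximal. It therefore has a unique minimal subset $X$, and $X$ is a boundary. By Theorem \ref{t:null}, $X$ is null. This proves (1) and (2).

Let $\nu\in P(X)$ be \emph{stationary}, that is, $\nu=\sum_g\mu(g)\,g\nu$. Such a measure exists by the Markov--Kakutani theorem. We have $g\nu\le\nu/\mu(g)$ for all $g$. So the support of $\nu$ is invariant, and hence equal to $X$. We claim that
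\begin{equation}\label{e:poisson}
h_s(y)=\int_Xv_{e,s}(yz)\,d\nu(z)\qquad\forall s,y\in G .
\end{equation}
By stationarity the right side equals $\int\sum_g\mu^n(g)v_{e,s}(ygz)\,d\nu(z)$ for every $n$. Apply Lemma \ref{l:sync} to the coordinate $v_{e,s}\circ y$, with $z'=e$. It shows that this integral differs by $o(1)$ from
$$
\sum_g\mu^n(g)\,v_{e,s}(yg)=T^nv_{e,s}(y)=h_s(y)+T^n(\gamma_e-\gamma_s)(y).
$$
The last term tends to $0$ because $\rho<1$, and \eqref{e:poisson} follows.

By Lemma \ref{l:harm} we can fix $s,y\in G$ such that $h=h_s$ satisfies $h(y)\ne h(e)$. For $g\in G$ let $\theta(g)=\nu\{z\in X:gz\ne z\}$. From \eqref{e:poisson} and \eqref{e:bound} we get
$$
|h(g)-h(e)|\le R(e,s)\,\theta(g),\qquad|h(gy)-h(y)|\le R(e,s)\,\theta(g)/\mu(y).
$$
Hence there is $\theta_0>0$ such that $|h(gy)-h(g)|\ge\frac12|h(y)-h(e)|$ for all $g$ in the set $F=\{g:\theta(g)<\theta_0\}$. On the other hand,
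$$
\sum_g|h(gy)-h(g)|^2\le2\En(h)/\mu(y)<\infty .
$$
So $F$ is finite. Since $N\subset F$, the kernel is finite. As $G$ is infinite, so is $X$.

Suppose now that $g$ fixes a nonempty open set $U\subset X$ pointwise. Choose $k_n\in G$ such that $k_n\nu$ converges to a point mass in $U$. Then
$$
\theta(k_n^{-1}gk_n)\le1-(k_n\nu)(U)\to0 .
$$
These conjugates eventually lie in the finite set $F$, so $\theta$ vanishes on one of them. Since $\nu$ has full support, that conjugate belongs to $N$, and hence so does $g$. This proves (3). The last assertion follows from Lemma \ref{l:facts}.4.
\end{proof}

\subsection{Torsion groups}

L\"uck and Osin \cite{LO} proved that for every prime $p$ there is a finitely generated residually finite $p$-group with positive first $\ell^2$-Betti number. Here a \emph{$p$-group} is a group in which the order of every element is a power of $p$.

\begin{cor}\label{c:torsion}
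For every prime $p$ there is a finitely generated residually finite $p$-group $G$ with the following properties.
\begin{enumerate}
\item $G$ has a minimal, strongly proximal, topologically free, null action on a compact metric space, with no invariant probability measure.
\item $Tame(G)$ is not amenable.
\item $G$ acts by linear isometries on a separable Rosenthal space $V$ in such a way that some nonempty invariant weak$^*$ compact convex set $Q\subset V^*$ contains no fixed point.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{t:main} to a group $G_0$ of L\"uck and Osin, and put $G=G_0/N$. This is a finitely generated $p$-group. It is residually finite because the finite set $N$ is closed in the profinite topology of $G_0$. The boundary $X$ gives (1) and (2).

For (3), use Lemma \ref{l:facts}.3 to realize $X$ in the dual of a separable Rosenthal space, and let $Q$ be its weak$^*$ closed convex hull. The barycenter map $P(X)\to Q$ is a continuous equivariant surjection. By strong proximality, every orbit closure in $Q$ therefore meets $X$. A fixed point of $Q$ would thus lie in $X$, which is minimal and infinite.
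\end{proof}

\begin{remarks}
(1) An element of finite order cannot map a set onto a proper subset of itself. So in Corollary \ref{c:torsion} every measure on $X$ can be contracted to a point, although no subset of $X$ is compressed by any element of $G$. Such compressions are what the ping-pong proofs of Theorem \ref{t:Mar} and its relatives produce.

(2) The condition $\bt(G)>0$ is not necessary for the nonamenability of $Tame(G)$. For example, $\bt(F_2\times F_2)=0$, and this group acts through one factor on a nontrivial tame boundary of $F_2$.
\end{remarks}

\section{A fixed point theorem for groups satisfying a law}\label{s:law}

\subsection{Stationary measures and nonsensitivity}\label{s:stat}

In this subsection $G$ is a countable group and $(X,d)$ is a metric tame $G$-boundary. We fix a symmetric probability measure $\mu$ with support $G$, and a $\mu$-stationary measure $\nu\in P(X)$. As before, $\nu$ has full support. We write $B(x,\eta)$ for the open ball in $X$, and put
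$$
\kappa(g)=\iint d(gx,gy)\,d\nu(x)\,d\nu(y).
$$

The first lemma adapts the classical argument for projective actions \cite{Fur,GR}. Functions of Baire class 1 take the place of quasi-projective maps.

\begin{lem}\label{l:prox}
\begin{enumerate}
\item $\sum_g\mu^n(g)\kappa(g)\to0$ as $n\to\infty$.
\item If $\Sigma\subset X$ is closed and $\nu(\Sigma)>0$, then $\sup_g\nu(g\Sigma)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega=(g_1,g_2,\dots)$ be a sequence of independent elements with distribution $\mu$, and let $w_n=g_1\cdots g_n$. For $f\in C(X)$ the sequence $(w_n\nu)(f)$ is a bounded martingale. Its increments are orthogonal, so
$$
\sum_n\Ex\sum_g\mu(g)\,|(w_ng\nu)(f)-(w_n\nu)(f)|^2\le\|f\|_\infty^2 .
$$
Since $C(X)$ is separable, for almost every $\omega$ there is $\nu_\omega\in P(X)$ such that $w_ng\nu\to\nu_\omega$ for all $g\in G$. Moreover $\Ex\,\nu_\omega=\nu$.

Fix such an $\omega$. By Lemma \ref{l:facts}.2 a subsequence of $(w_n)$ converges pointwise to a map $q:X\to X$. Dominated convergence gives $q_*(g\nu)=\nu_\omega$ for all $g$. The map $q$ is of Baire class 1, so it has a point of continuity $x_0$. Letting $g\nu$ tend to $\delta_{x_0}$, we get $\nu_\omega=\delta_{q(x_0)}$.

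Thus $\nu_\omega=\delta_{z(\omega)}$ for a random point $z(\omega)$ with distribution $\nu$. In particular $\kappa(w_n)\to0$ almost surely, which gives (1). Next, $z(\omega)=w_n\,z(g_{n+1},g_{n+2},\dots)$, and therefore
$$
\nu(w_n^{-1}\Sigma)=\Prob\bigl(z(\omega)\in\Sigma\mid g_1,\dots,g_n\bigr).
$$
By martingale convergence this tends to $1$ almost surely on the event $\{z(\omega)\in\Sigma\}$. That event has probability $\nu(\Sigma)>0$, and (2) follows.
\end{proof}

The next lemma says that a random element is unlikely to be sensitive at a random point. The idea of extracting an independent sequence from a singular set of positive measure appears, for almost automorphic systems, in \cite{FGJO}.

\begin{lem}\label{l:ns}
For every $\eps>0$,
$$
\lim_{\eta\to0}\ \limsup_{n\to\infty}\ (\mu^n\times\nu)\{(g,x):\diam gB(x,\eta)>\eps\}=0 .
$$
\end{lem}

\begin{proof}
The limit exists by monotonicity. Suppose that it exceeds $2\delta>0$. Then for each $k$ there are infinitely many $n$ for which the elements $g$ with
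$$
\nu\{x:\diam gB(x,1/k)>\eps\}>\delta
$$
form a set of $\mu^n$-measure greater than $\delta$. By Lemma \ref{l:prox}.1 we can choose such an element $g_k$ with $\kappa(g_k)<1/k$. Let $B_k$ be the corresponding open set of points $x$, so that $\nu(B_k)>\delta$.

Along a subsequence, $g_k\nu$ converges to a point mass $\delta_z$. Put $f=d(\cdot,z)$ and $A_k=\{f\circ g_k\ge\eps/2\}$. Every point of $B_k$ is within $1/k$ of the closed set $A_k$. Along a further subsequence, $A_k$ converges in the Hausdorff metric to a closed set $\Sigma$. Every neighborhood of $\Sigma$ then contains some $B_k$, so $\nu(\Sigma)\ge\delta$.

Let $O_1,\dots,O_m$ be any nonempty open sets. Each has positive measure. By Lemma \ref{l:prox}.2 there is $t\in G$ such that $\Sigma$ meets every $tO_i$. For large $k$ in our subsequence, $A_k$ also meets every $tO_i$. So does the set $\{f\circ g_k<\eps/6\}$, because its measure tends to $1$. Hence for some $g=g_kt$ the function $f\circ g$ takes, on each $O_i$, both a value below $\eps/6$ and a value above $\eps/3$.

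Given an $(\eps/6,\eps/3)$-independent family of $j$ translates of $f$, apply this to the $2^j$ open sets which witness its independence. We obtain one more translate which keeps the family independent. By induction there is an infinite independent family, contrary to tameness.
\end{proof}

\subsection{Laws and amenability of $Tame(G)$}

A group \emph{satisfies a law} if some nonempty reduced word takes the value $e$ under every substitution of group elements for its variables.

\begin{thm}\label{t:law}
If $G$ satisfies a law, then every tame $G$-system has an invariant probability measure.
\end{thm}

\begin{proof}
Suppose that a tame system $Y$ has no such measure. By compactness of $P(Y)$ there are finite sets $S\subset G$ and $\mathcal F\subset C(Y)$ such that no $\lambda\in P(Y)$ satisfies $\lambda(f\circ s)=\lambda(f)$ for all $s\in S$ and $f\in\mathcal F$. Replace $G$ by the subgroup generated by $S$, and $Y$ by the factor defined by the translates of $\mathcal F$. Now $G$ is countable and $Y$ is tame and metrizable. Since measures lift from factors, there is still no invariant measure.

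By Lemma \ref{l:facts}.2 and dominated convergence, $P(Y)$ is tame. By Lemma \ref{l:facts}.5 it contains a boundary $X$. As $P(Y)$ has no fixed point, $X$ has more than one point. Take $d,\mu,\nu$ as in Subsection \ref{s:stat}.

In a law of $G$, replace each variable by a product of two new variables, using disjoint pairs for distinct variables. The result is a law $W$ in which \emph{adjacent letters always involve different variables}. Substitute for these variables independent random elements with distribution $\mu^n$, and let $a_L,\dots,a_1$ be the values of the successive letters of $W$. Then $a_L\cdots a_1=e$. Each $a_i$ has distribution $\mu^n$, because $\mu$ is symmetric, and $a_{i+1}$ is independent of $a_i$.

Let $x,y$ be random points with distribution $\nu$, independent of each other and of the variables. For random points $\xi,\xi'$ depending on $n$, write $\xi\approx\xi'$ if $d(\xi,\xi')\to0$ in probability as $n\to\infty$. Suppose that $\xi$ has distribution $\nu$ and is independent of $a_i$. Then:
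\begin{enumerate}
\item[(a)] $a_i\xi\approx a_iy$;
\item[(b)] $\xi'\approx\xi$ implies $a_i\xi'\approx a_i\xi$, for arbitrary $\xi'$.
\end{enumerate}
For (a), integrate the inequality $d(a_i\xi,a_iy)\le d(a_i\xi,a_iz)+d(a_iz,a_iy)$ with respect to $d\nu(z)$. This gives $\Ex\,d(a_i\xi,a_iy)\le2\Ex\,\kappa(a_i)$, and Lemma \ref{l:prox}.1 applies. Assertion (b) follows from Lemma \ref{l:ns} and the estimate
$$
\Prob\bigl(d(a_i\xi',a_i\xi)>\eps\bigr)\le\Prob\bigl(d(\xi',\xi)\ge\eta\bigr)+\Prob\bigl(\diam a_iB(\xi,\eta)>\eps\bigr).
$$

We show by induction that $a_i\cdots a_1x\approx a_iy$. For $i=1$ this is (a). Assume it for some $i<L$. The point $\xi=a_iy$ has distribution $\nu$ by stationarity, and it is independent of $a_{i+1}$. So (b) and then (a) give
$$
a_{i+1}a_i\cdots a_1x\approx a_{i+1}\xi\approx a_{i+1}y .
$$
For $i=L$ we obtain $x\approx a_Ly$. The same induction, started at $y$ instead of $x$, gives $y\approx a_Ly$. Hence $x=y$ almost surely, and $\nu$ is a point mass. This is impossible, since the support of $\nu$ is $X$.
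\end{proof}

\begin{cor}\label{c:law}
Let $G$ be a group which satisfies a law.
\begin{enumerate}
\item $Tame(G)$ is amenable.
\item If $G$ acts by linear isometries on a Rosenthal space $V$, then every nonempty invariant weak$^*$ compact convex subset of $V^*$ contains a fixed point.
\item Every minimal metrizable tame $G$-system is almost automorphic. If $G$ is finitely generated and has finite exponent, then every such system is finite.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Use Lemma \ref{l:facts}.4.

(2) The set is a tame system by Lemma \ref{l:facts}.3. The barycenter of an invariant measure on it is a fixed point.

(3) The first assertion follows from \cite[Cor.~5.4]{Gl-str}. For the second, the equicontinuous factor is a homogeneous space of a compact group $K$ in which $G$ has dense image. By Burnside's theorem on linear groups of finite exponent and the Peter--Weyl theorem, $K$ is profinite. By the solution of the restricted Burnside problem \cite{Zel}, $K$ is finite. An almost one-to-one extension of a finite system has an isolated point, and a minimal system with an isolated point is finite.
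\end{proof}

The free Burnside groups of rank at least $2$ and odd exponent at least $665$ are nonamenable \cite{Ad}. Corollary \ref{c:law} thus gives nonamenable torsion groups with $Tame(G)$ amenable. It also shows that the groups in Corollary \ref{c:torsion} cannot have finite exponent.

\section{Concerning wreath products}\label{s:wreath}

It remains to see that a free subgroup does not force $Tame(G)$ to be nonamenable. Recall that $H\wr\Z$ is generated by $H$ and an element $t$, and that the conjugates $H_i=t^iHt^{-i}$, $i\in\Z$, commute with one another. Shi, Wang and Yu \cite[Theorem D]{SWY} showed that every minimal set of an action of $F_2\wr\Z$ on a regular curve carries an invariant measure. The next result shows that tameness suffices. It may be compared with Monod's vanishing theorem for the bounded cohomology of these groups with separable dual coefficients \cite{Mon}.

\begin{prop}\label{p:wreath}
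For every group $H$ the algebra $Tame(H\wr\Z)$ is amenable.
\end{prop}

\begin{proof}
Let $X$ be a tame $(H\wr\Z)$-system. We must find an invariant measure, and by compactness of $P(X)$ we may assume that $H$ is finitely generated. Let $\mu_0$ be a probability measure with support $H$, and let $\mu_i$ be its conjugate on $H_i$. The convolutions by the $\mu_i$ are commuting continuous affine maps of $P(X)$. By the Markov--Kakutani theorem their common fixed points form a nonempty compact convex set. This set is $t$-invariant, so it contains a measure $\lambda$ with $t\lambda=\lambda$.

Fix $h\in H$ and put $h_i=t^iht^{-i}$. Then $h_i\lambda\le\lambda/\mu_0(h)$. We claim that $h_i\lambda\to\lambda$ as $i\to\infty$. Let $F\in C(X)$, let $k_1,\dots,k_n$ be independent with distributions $\mu_1,\dots,\mu_n$, and put $U=(k_1\cdots k_n\lambda)(F)$. Since the $k_i$ commute and $\lambda$ is fixed by every $\mu_j$,
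$$
\Ex(U\mid k_i)-\Ex U=(k_i\lambda-\lambda)(F).
$$
These random variables are the projections of $U$ onto pairwise orthogonal subspaces of $L^2$. Bessel's inequality gives
$$
\mu_0(h)\sum_{i=1}^n|(h_i\lambda-\lambda)(F)|^2\le\|F\|_\infty^2\qquad\forall n,
$$
and the claim follows.

Now let $f\in C(X)$ and $f_i=f\circ t^{-i}$. As $\lambda$ is $t$-invariant, for all $i,j$ we have
\begin{align*}
|(h\lambda-\lambda)(f)|&=|(h_i\lambda-\lambda)(f_i)|\\
&\le|(h_i\lambda-\lambda)(f_j)|+\bigl(1+\mu_0(h)^{-1}\bigr)\|f_i-f_j\|_{L^1(\lambda)} .
\end{align*}
By Lemma \ref{l:facts}.2 some subsequence of $(f_i)_{i\ge1}$ converges pointwise, and hence in $L^1(\lambda)$. Let first $i$ and then $j$ tend to infinity along it. We get $h\lambda=\lambda$. Thus $\lambda$ is fixed by $H$ and by $t$.
\end{proof}

\begin{cor}
For finitely generated groups $G$, neither of the following two properties implies the other:
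\begin{enumerate}
\item $Tame(G)$ is amenable.
\item $G$ has no nonabelian free subgroup.
\end{enumerate}
\end{cor}

\begin{proof}
The group $F_2\wr\Z$ satisfies (1) but not (2). The groups of Corollary \ref{c:torsion} satisfy (2) but not (1).
\end{proof}

\end{document}
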